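# SPECTRAL DYNAMICS AND DECAYING TURBULENCE IN THE LIMIT OF LARGE DIMENSION

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We solve the unforced incompressible Navier–Stokes equations on the $n$-dimensional torus in the limit $n\to\infty$, for Gaussian initial data with any prescribed band-limited energy spectrum. For every viscosity $\nu>0$ and on every finite time interval, all Leray–Hopf solutions approach one explicit field. Its gradient is the Riccati transform of a Gaussian matrix. Its energy, dissipation and energy spectrum are determined by a single scalar ODE.

Letting $\nu\to0$ in this solution, we find a critical time $t_*$, the breakdown time of the restricted Euler dynamics of a typical gradient. The enstrophy diverges at $t_*$. After $t_*$, energy is dissipated at an explicit positive rate, it eventually decays like $t^{-2}$, and the spectrum has a $k^{-2}$ tail. The inviscid cascade obeys Smoluchowski's coagulation equation, and anomalous dissipation corresponds to gelation.

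## Contents

1. Introduction
2. Basic equations and the Gaussian ensemble
3. Spectral dynamics of a random velocity gradient
4. Dusty medium flow below the critical threshold
5. The incompressibility constraint
6. Navier–Stokes dynamics
7. The vanishing viscosity limit
8. Concluding remarks
9. Appendix. Uniform bounds for the Gaussian field

## 1. INTRODUCTION

In a turbulent flow, the nonlinearity amplifies velocity gradients until even a very small viscosity removes energy at a finite rate. The amplification is governed by the equation for $M=\nabla u$,
$$\partial_tM+u\cdot\nabla M+M^2=\nu\Delta M-\nabla\otimes\nabla p,$$
whose main difficulty is the nonlocal pressure Hessian. The restricted Euler model of Vieillefosse [15] keeps only its isotropic part. Liu and Tadmor [14] studied this model in every dimension $n$ through the Riccati dynamics of the eigenvalues of $M$, together with the pressureless "dusty medium" model. They closed by asking how such restricted dynamics relates to real flows [14, Remark 8.3]. We answer this question for random data in large dimension.

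The hope that turbulence becomes solvable as $n\to\infty$ goes back to Fournier, Frisch and Rose [10]. They found that each term of the short-time expansion has a finite limit, in which only right-angled triads interact, but they did not sum the expansion. Later predictions disagree. Yakhot [16] argued for Kolmogorov scaling, whereas Falkovich, Fouxon and Oz [8] proposed Burgers scaling. Renormalization group and closure computations can be found in [1, 7], and a replica treatment of potential Burgers flow in [4]. We know of no rigorous solution of the problem. Rigorous examples of anomalous dissipation in fixed dimension, such as [5, 6], use specially designed flows.

Our data are random superpositions of Fourier modes in a periodic box, with energy $m_j$ per velocity component on the shell $|k|^2=j$. Put
$$(1.1)\qquad \Phi(\rho)=\sum_j m_je^{-2j\rho},\qquad \Omega(\rho)=\sum_j jm_je^{-2j\rho},\qquad t_*=\Omega(0)^{-1/2},$$
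and let $\rho(t)$ solve
$$(1.2)\qquad \rho'=\frac{\nu}{1-t^2\Omega(\rho)},\qquad \rho(0)=0 .$$
Our main result, Theorem 6.1, states that as $n\to\infty$ every Leray–Hopf solution approaches the field $v$ defined implicitly by
$$(1.3)\qquad v(t,x)=\big(e^{\rho(t)\Delta}f\big)\big(x-t\,v(t,x)\big).$$
Here $f$ is the initial velocity, up to a negligible modification. In particular, the energy per component converges to $\Phi(\rho(t))$. The result holds for all finite times and all $\nu>0$, with no smallness or closure hypothesis. Theorem 6.2 gives the entire energy spectrum, and Theorem 7.1 gives its inviscid limit.

For example, if all the energy starts on the first shell, with $m_1=1$, then $t_*=1$ and
$$\lim_{\nu\to0}\lim_{n\to\infty}\ \frac1n\int|u(t,x)|^2dx=\min\{1,t^{-2}\}.$$
For $t\ge1$ the limiting energy on the $j$-th shell is $t^{-2}j^{j-1}e^{-j}/j!$. Throughout the paper, the limit $n\to\infty$ is taken at positive viscosity whenever $t\geq t_*$. We make no claim about $\nu\to0$ in a fixed dimension.

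The proof rests on one observation. Consider the inviscid Burgers flow at time $t$ issued from $e^{\rho\Delta}f$. In large dimension, the Laplacian acts on this two-parameter family as $(1-t^2\Omega(\rho))^{-1}\partial_\rho$. Viscosity therefore only moves the parameter $\rho$, and by (1.2) it moves it just fast enough to keep the Riccati dynamics below its breakdown threshold.

We proceed as follows. In §2 we describe the ensemble. In §3 we study the Riccati dynamics of a Gaussian matrix, and in §4 we construct the two-parameter family. In §5 we make it exactly divergence free while keeping a Lipschitz bound independent of $n$. This removes the pressure, and in §6 it permits a comparison with arbitrary weak solutions. The inviscid limit is computed in §7, and §8 comments on the scope of the results. The Appendix contains the uniform Gaussian estimates.

## 2. BASIC EQUATIONS AND THE GAUSSIAN ENSEMBLE

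**2.1. The Navier–Stokes equations.** On $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$, with its measure normalized to one, consider
$$(2.1)\qquad \partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \nabla\cdot u=0,\qquad u(0)=u_0 .$$
We write $(\nabla u)_{il}=\partial_lu_i$. The Euclidean and Frobenius norms are denoted by $|\cdot|$, and the operator norm by $|\cdot|_{op}$. For vector and matrix fields we use the norm *per component*,
$$\|u\|^2=\langle u,u\rangle=\frac1n\int_{\mathbb T^n}|u|^2dx .$$

A *solution* is a weak solution, weakly continuous in $L^2$, such that for all $t$
$$\|u(t)\|^2+2\nu\int_0^t\|\nabla u\|^2ds\le\|u_0\|^2 .$$
For $\nu=0$ the integral term is omitted. For $\nu>0$ these are the Leray–Hopf solutions, which exist globally in every dimension.

**2.2. The initial data.** Fix $m_1,\dots,m_K\ge0$, not all zero. Let $\gamma_k\in\mathbb C^n$, $k\in\mathbb Z^n\setminus\{0\}$, be standard complex Gaussian vectors, with $\mathbb E|\gamma_{k,i}|^2=1$, independent apart from the relation $\gamma_{-k}=\overline{\gamma_k}$. Let $N_j=\#\{k:|k|^2=j\}$, and set
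$$(2.2)\qquad u_0(x)=\sum_{j=1}^K\sqrt{\frac{m_j}{N_j}}\sum_{|k|^2=j}\Big(I-\frac{k\otimes k}{|k|^2}\Big)\gamma_k\,e^{ik\cdot x}.$$

It is convenient to compare $u_0$ with
$$(2.3)\qquad f(x)=\sum_{j=1}^K\sqrt{\frac{m_j}{\#S_j}}\sum_{k\in S_j}\gamma_ke^{ik\cdot x},\qquad S_j=\{k\in\{0,\pm1\}^n:|k|^2=j\}.$$
The set $S_j$ has $2^j\binom nj$ elements, and the rest of the shell has $O(n^{j-1})$. The projection in (2.2) removes one direction out of $n$. Hence
$$(2.4)\qquad \mathbb E\|u_0-f\|^2=O(1/n).$$

Write $f^\rho=e^{\rho\Delta}f$ for $\rho\in\mathbb R$. Its components are independent, identically distributed, stationary Gaussian fields, with
$$\mathbb E(f_i^\rho)^2=\Phi(\rho),\qquad \mathbb E\,\partial_lf^\rho_i\,\partial_qf^\rho_i=\frac{\Omega(\rho)}n\delta_{lq}.$$
At a fixed point the second derivatives are independent of the first, because their covariances are averages of odd functions of $k$.

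Below, $n$ is large and constants never depend on $n$. The following lemma is proved in the Appendix.

**Lemma 2.1** (Uniform bounds). *There are events $\mathcal E_n$, with $\mathbb P(\mathcal E_n)\to1$, on which the following holds for $\rho$ in any fixed bounded interval. Let $h=f^\rho$ or $h=\Delta f^\rho$, and let $N=(\partial_l^2h_i)_{il}$. Then for all $y,\theta,\xi,\eta\in\mathbb R^n$,*
$$(2.5)\qquad |h|\le C\sqrt n,\qquad |\nabla h|_{op}+|N|_{op}\le C,\qquad \Big|\sum_{l\ne q}\xi_l\eta_q\,\partial_l\partial_qh\Big|\le\frac{C|\xi||\eta|}{\sqrt n},$$
$$(2.6)\qquad |\nabla h(y+\theta)-\nabla h(y)|_{op}\le C\max_l|\theta_l|,$$
$$(2.7)\qquad \big|\nabla h(y+\theta)-\nabla h(y)\,\mathrm{diag}(\cos\theta_l)-N(y)\,\mathrm{diag}(\sin\theta_l)\big|_{op}\le\frac{C|\theta|}{\sqrt n}.$$

**2.3. The closure equation.** Note that $\Phi'=-2\Omega$ and $\Omega'\le-2\Omega$. Define $\rho_*(t)=0$ for $t\le t_*$, and define $\rho_*(t)$ by $t^2\Omega(\rho_*)=1$ for $t\ge t_*$.

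**Lemma 2.2.** *For $\nu>0$ the solution $\rho=\rho_\nu$ of (1.2) is global, and $\sup_t t^2\Omega(\rho_\nu(t))<1$. As $\nu\to0$, $\rho_\nu\to\rho_*$ locally uniformly.*

*Proof.* The function $H=t^2\Omega(\rho_\nu)$ satisfies
$$H'\le 2H\Big(\frac1t-\frac\nu{1-H}\Big).$$
If $H\ge\frac12$, then $t>t_*/2$. Hence $H$ cannot exceed $\max\{\frac12,1-\nu t_*/2\}$. This proves the first assertion, and also that $\rho_\nu\ge\rho_*$.

Fix $\eta>0$. Wherever $\rho_\nu\ge\rho_*+\eta$ we have $H\le e^{-2\eta}$, so $\rho_\nu'\le\nu/(1-e^{-2\eta})$. Since $\rho_*$ is nondecreasing, $\rho_\nu(t)\le\rho_*(t)+\eta+\nu t/(1-e^{-2\eta})$. □

For $\nu=0$ we take $\rho\equiv0$ on $[0,t_*)$.

## 3. SPECTRAL DYNAMICS OF A RANDOM VELOCITY GRADIENT

We now treat $t$ and $\rho$ as independent parameters, and write $z=(t,\rho)$. Fix a compact set $D$ in the *subcritical region*
$$\{t\ge0,\ \rho\ge0,\ t^2\Omega(\rho)<1\}.$$
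Put
$$\sigma=t\sqrt{\Omega(\rho)},\qquad \sigma_0=\max_D\sigma<1,\qquad g=\frac1{1-\sigma^2}.$$
Free particles starting from the velocity $f^\rho$ move by the map $X_z(y)=y+tf^\rho(y)$. At a label $y$ set
$$(3.1)\qquad M_0=\nabla f^\rho(y),\qquad G=(I+tM_0)^{-1},\qquad M=M_0G=GM_0 .$$
Thus $M$ solves the Riccati equation $\partial_tM+M^2=0$. For fixed $(z,y)$ we have $M_0=\sqrt\Omega\,\Gamma$, where $\Gamma$ has independent $\mathcal N(0,1/n)$ entries.

Call a statement about $(z,y)$ *typical* if the probability that $\mathcal E_n$ holds and the statement fails tends to zero, uniformly in $z\in D$ and $y$. Call a quantity $Q$ *typically small* if $|Q|\le\eta$ is typical for each $\eta>0$.

**Lemma 3.1** (Spectral dynamics). *There is $c>0$ such that, typically, $\det(I+tM_0)>0$ and $|G|_{op}\le1/(2c)$. The following quantities are typically small:*
$$\frac{|f^\rho|^2}n-\Phi,\qquad \frac{|M|^2}n-g\Omega,\qquad \frac1n\sum_i\big(M_{ii}^2+(M^2)_{ii}^2\big),$$
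$$\frac1{\sqrt n}\Big|\sum_{l,q}(GG^\top-gI)_{lq}\,\partial_l\partial_qf^\rho\Big|.$$

*Proof.* The first quantity is small by the law of large numbers.

We use the theorem of Bai and Yin [3] that $\limsup_n|\Gamma^a|_{op}\le a+1$ almost surely, for each fixed integer $a\geq1$. Choose $b$ with $(b+2)\sigma_0^b\le\frac12$. The event
$$\mathcal B=\{|\Gamma^a|_{op}\le a+2\ \text{ for }1\le a\le b\}$$
has probability tending to one. On $\mathcal B$, the series $G=\sum_a(-\sigma\Gamma)^a$ converges geometrically, uniformly for $0\le\sigma\le\sigma_0$. This bounds $G$. The determinant is positive by continuity in $\sigma$.

Next, the vectors $(\Gamma^\top)^ae_1$, $a=0,1,\dots$, are asymptotically orthonormal in probability. To see this, let $\xi_0=e_1,\xi_1,\dots$ be their Gram–Schmidt orthonormalization. Given $\Gamma^\top\xi_0,\dots,\Gamma^\top\xi_{a-1}$, the vector $\Gamma^\top\xi_a$ has law $\mathcal N(0,I/n)$. Thus $|\Gamma^\top\xi_a-\xi_{a+1}|\to0$ in probability, and the claim follows by induction.

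Consequently $(\Gamma^a(\Gamma^\top)^{a'})_{11}\to\delta_{aa'}$. Summing the series gives, in probability and uniformly on $D$,
$$(GG^\top)_{11}\to g,\qquad (MM^\top)_{11}\to g\Omega,\qquad M_{11}\to0,\qquad (M^2)_{11}\to0 .$$
These entries are bounded on $\mathcal B$, and the coordinates are exchangeable. Hence the second and third quantities are typically small. So is $\frac1n\sum_lH_{ll}^2$, where $H=GG^\top-gI$.

Finally, condition on $M_0$, which is independent of the second derivatives. For $k\in S_j$ we have $(k^\top Hk)^2\le j^2\sum_{l,q}k_l^2k_q^2H_{lq}^2$. Averaging over $S_j$ gives
$$\mathbb E\Big[\frac1n\Big|\sum_{l,q}H_{lq}\partial_l\partial_qf^\rho\Big|^2\,\Big|\,M_0\Big]\le\frac Cn\sum_lH_{ll}^2+\frac{C}{n^2}|H|^2 .$$
Since $|H|^2\le Cn$ on $\mathcal B$, the last assertion follows. □

The velocity has size $\sqrt n$. To cut it off at a bounded cost in the gradient, we need invertibility on balls of radius comparable to $\sqrt n$.

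**Lemma 3.2** (Robust invertibility). *There are constants $\Lambda$ and $\delta\in(0,1)$ for which the following statement is typical:*
$$(3.2)\qquad \det(I+tM_0)>0\ \text{ at }(z,y),\qquad |G(z',y')|_{op}\le\Lambda\ \text{ whenever }|z'-z|\le\delta,\ |y'-y|\le\delta\sqrt n .$$

*Proof.* The least singular value $s_{\min}$ of $I+\sigma\Gamma$ is an $n^{-1/2}$-Lipschitz function of $n^2$ standard Gaussians. By Lemma 3.1 its median is at least $2c$. Gaussian concentration [12] gives
$$\mathbb P(s_{\min}<c)\le e^{-c^2n/2}.$$

Let $\eta>0$. Round each coordinate of $y'-y$ toward zero to a multiple of $\eta$. The resulting points lie in $y+\eta\{l\in\mathbb Z^n:|l|^2\le\alpha^2n\}$, where $\alpha=\delta/\eta$. For every $\beta>0$, their number is at most
$$\Big(e^{\beta\alpha^2}\sum_{a\in\mathbb Z}e^{-\beta a^2}\Big)^n .$$
Choose $\beta$ large and then $\alpha$ small, so that this is at most $e^{c^2n/4}$. By stationarity and a union bound, typically $s_{\min}\ge c$ at all these points, for the parameter $z$.

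By (2.5) and (2.6), passing from such a point to $(z',y')$ changes $tM_0$ by at most $C(\eta+\delta)$ in operator norm. Take $\eta$ so small that this is at most $c/2$, and put $\Lambda=2/c$. □

Typical statements about labels $y$ can be transferred to positions $x$. For a random function $a$ on $D$ which is bounded by a constant on $\mathcal E_n$, we write
$$a=o(1)\quad\text{if}\quad \sup_{z\in D}\mathbb E\big[1_{\mathcal E_n}|a(z)|\big]\to0 .$$
Integrals of such functions along deterministic curves in $D$ tend to zero in probability.

**Lemma 3.3** (From labels to positions). *If $B_z\subset\mathbb T^n$ is the set of labels at which a typical statement fails, then $|X_z(B_z)|=o(1)$.*

*Proof.* Expand the determinant in principal minors, which are uncorrelated. This gives
$$\mathbb E\det(I+\sigma\Gamma)^2=\sum_{a=0}^n\binom na\,a!\,\frac{\sigma^{2a}}{n^a}\le\frac1{1-\sigma_0^2}.$$
The area formula gives $|X_z(B_z)|\le\int_{B_z}|\det(I+tM_0)|\,dy$. By the Cauchy–Schwarz inequality,
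$$\mathbb E\big[1_{\mathcal E_n}|X_z(B_z)|\big]\le C\big(\mathbb E[1_{\mathcal E_n}|B_z|]\big)^{1/2}\to0 .\qquad\square$$

## 4. DUSTY MEDIUM FLOW BELOW THE CRITICAL THRESHOLD

From now on we work on $\mathcal E_n$, and lift $X_z$ to $\mathbb R^n$. Let $\mathcal G\subset D\times\mathbb R^n$ be the set of $(z,x)$ such that *every* preimage $y$ of $x$ under $X_z$ satisfies (3.2). Its slices $\mathcal G_z$ are periodic, and Lemmas 3.2 and 3.3 give
$$(4.1)\qquad |\mathbb T^n\setminus\mathcal G_z|=o(1).$$
The map $X_z$ has degree one on the torus, and all preimages of a point of $\mathcal G_z$ have positive Jacobian. Therefore *each point of $\mathcal G_z$ has exactly one preimage*.

Give $\mathbb R^2\times\mathbb R^n$ the norm $|z|+n^{-1/2}|x|$, and let $d$ be the distance to $\mathcal G$.

**Lemma 4.1** (Inverse map). *There is $\delta_1>0$ such that on $\mathcal N=\{d<\delta_1\}$ there is a smooth function $y(z,x)$ with*
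$$X_z(y(z,x))=x,\qquad |G(z,y(z,x))|_{op}\le\Lambda .$$
*The function $y(z,x)-x$ is periodic in $x$.*

*Proof.* Start at a point of $\mathcal G$ and its preimage. Lift the segments of the ball of radius $3\delta_1$ about this point by solving
$$\dot y=G\,(\dot x-\partial_zX_z\cdot\dot z).$$
Since $|\partial_zX_z|\le C\sqrt n$, for small $\delta_1$ the solution stays in the region described in (3.2). This gives a smooth branch of the inverse on the ball.

Suppose the balls of radius $\delta_1$ about two points of $\mathcal G$ meet. The branch belonging to the first point is defined at the second, and there it must equal the unique preimage. Both branches are local inverses, so they agree on the convex intersection of their domains. Thus the branches fit together on $\mathcal N$. Uniqueness of preimages on $\mathcal G$ also gives the periodicity. □

On $\mathcal N$ define $V(z,x)=f^\rho(y(z,x))$, so that $V=f^\rho(x-tV)$. The matrices in (3.1) and the derivatives of $f^\rho$ are now evaluated at $y(z,x)$. Implicit differentiation gives $\nabla y=G$ and
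$$(4.2)\qquad \nabla V=M,\qquad \partial_tV+V\cdot\nabla V=0,$$
$$(4.3)\qquad \partial_\rho V=G\,\Delta f^\rho,\qquad \Delta V=G\sum_{l,q}(GG^\top)_{lq}\,\partial_l\partial_qf^\rho .$$
By (2.5),
$$(4.4)\qquad |M|_{op}\le C,\qquad |V|+|\partial_zV|+|\Delta V|\le C\sqrt n\qquad\text{on }\mathcal N .$$
For the bound on $\Delta V$, the terms with $l=q$ give $N$ applied to a vector with bounded entries. The other terms form a sum, over the $n$ columns of $G$, of vectors of size $Cn^{-1/2}$.

Mollifying a function of $d$, choose a smooth periodic cutoff $0\le\chi\le1$ such that
$$\chi=1\ \text{ on }\{d\le\delta_1/4\},\qquad \chi=0\ \text{ on }\{d\ge\delta_1/2\},\qquad |\partial_z\chi|\le C,\qquad |\nabla\chi|\le Cn^{-1/2}.$$
Put $W=\chi V$. Then $\nabla W=\chi M+V\otimes\nabla\chi$, with $|V\otimes\nabla\chi|\le C$. Hence everywhere
$$(4.5)\qquad |\nabla W|_{op}\le C,\qquad |W|+|\partial_zW|\le C\sqrt n .$$

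**Lemma 4.2** (Transport and diffusion). *We have*
$$\|\partial_tW+W\cdot\nabla W\|=o(1),\qquad \Delta W=g\,\partial_\rho W+b+\operatorname{div}F,\qquad \|b\|+\|F\|=o(1).$$
*Moreover, the following quantities are $o(1)$:*
$$\|W\|^2-\Phi,\qquad \int\Big|\frac{|\nabla W|^2}n-g\Omega\Big|dx,\qquad \frac1n\sum_i\int\Big((\nabla W)_{ii}^2+\big((\nabla W)^2\big)_{ii}^2\Big)dx .$$

*Proof.* Take $F=V\otimes\nabla\chi$ and $b=\chi\Delta V+M\nabla\chi-g\,\partial_\rho W$, so that the identity for $\Delta W$ holds. By (4.4) and (4.5), each integrand in the statement, including its factor $1/n$, is bounded by a constant. By (4.1) we may therefore restrict the integrals to $\mathcal G_z$, near which $W=V$.

There $\partial_tW+W\cdot\nabla W$ and $F$ vanish. By (4.3),
$$b=G\sum_{l,q}(GG^\top-gI)_{lq}\,\partial_l\partial_qf^\rho .$$
All the remaining assertions follow from Lemmas 3.1 and 3.3. □

## 5. THE INCOMPRESSIBILITY CONSTRAINT

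Weak solutions can only be tested against exactly divergence-free fields. In place of the Leray projection, we average each component over its own coordinate:
$$U=\Pi W,\qquad (\Pi W)_i(x)=\frac1{2\pi}\int_{-\pi}^{\pi}W_i(x+se_i)\,ds .$$
Then $\partial_iU_i=0$ for every $i$, so $\nabla\cdot U=0$. The operator $\Pi$ is an orthogonal projection in $L^2$ and commutes with derivatives.

Different rows of $\nabla U$ are averages over different circles, so a bound on its operator norm does not follow from (4.5). We use an inequality for the entrywise product $P\circ Q$ of matrices; see [11, §5.5]. Let $\mathsf r(P)$ be the largest Euclidean norm of a row of $P$, and $\mathsf c(Q)$ the largest norm of a column of $Q$. Then
$$(5.1)\qquad |P\circ Q|_{op}\le\mathsf r(P)\,\mathsf c(Q).$$
This follows by applying the Cauchy–Schwarz inequality to $\sum_{l,i}(\xi_lP_{li})(Q_{li}\eta_i)$.

**Lemma 5.1** (Dimension-free Lipschitz bound). *We have $|\nabla U|_{op}\le C$ on $D\times\mathbb T^n$.*

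*Proof.* Fix $(z,x)$. It suffices to bound, for $|s|\le\pi$, the matrix whose $i$-th row is $\nabla W_i(x+se_i)$. If $d(z,x)\ge3\delta_1/4$, this matrix vanishes for large $n$. Otherwise all the points $x+se_i$ lie in $\mathcal N$, which we now assume.

Since $|V_i(x+se_i)|\le|V_i(x)|+C$, the terms $V_i\nabla\chi$ contribute a matrix of bounded Frobenius norm. The factors $\chi$ multiply the rows by numbers in $[0,1]$. It remains to bound the matrix $L(s)$ with rows $e_i^\top M(x+se_i)$.

Below, $M_0$, $G$ and $N=(\partial_l^2f_i^\rho)$ without an argument are evaluated at $y=y(z,x)$. The symbol $O(1)$ denotes a matrix of bounded operator norm.

*Step 1: columns.* Let $\Theta(s)$ have columns $\theta^i=y(z,x+se_i)-y$. Then $Z=\Theta'$ has columns $G(x+se_i)e_i$. Hence $\mathsf c(Z)\le\Lambda$ and $|\theta^i|\le\pi\Lambda$. By (2.7),
$$(5.2)\qquad M_0(y+\theta^i)=M_0+M_0\,\mathrm{diag}(\cos\theta^i_l-1)+N\,\mathrm{diag}(\sin\theta_l^i)+E_i,\qquad |E_i|_{op}\le Cn^{-1/2}.$$
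Let $P$ and $Q$ be the matrices with entries $\cos\Theta_{li}-1$ and $\sin\Theta_{li}$. Their row norms satisfy $\mathsf r(P),\mathsf r(Q)\le\mathsf r(\Theta)\le|\Theta|_{op}$.

Insert (5.2) in the identities $(I+tM_0(y+\theta^i))Ze_i=e_i$. The errors $E_iZe_i$ form a matrix of bounded Frobenius norm, so
$$(I+tM_0)Z=I-tM_0(P\circ Z)-tN(Q\circ Z)+O(1).$$
By (5.1), $|\Theta'|_{op}\le C+C|\Theta|_{op}$. Since $\Theta(0)=0$, Gronwall's inequality gives $|\Theta|_{op}\le C$. In particular $\mathsf r(P),\mathsf r(Q)\le C$.

*Step 2: rows.* Let $Y$ have rows $e_i^\top G(x+se_i)$. Then $\mathsf r(Y)\le\Lambda$, and $Y=I-tL$ because $G=I-tM$. The $i$-th row of $L$ is the $i$-th row of $Y$ multiplied by $M_0(y+\theta^i)$. Thus (5.2) gives
$$L=YM_0+(YM_0)\circ P^\top+(YN)\circ Q^\top+O(1).$$
The rows of $YM_0$ and $YN$ are bounded, and Step 1 bounds the columns of $P^\top$ and $Q^\top$. By (5.1),
$$L=(I-tL)M_0+O(1).$$
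Therefore $L=(M_0+O(1))G$ is bounded. □

**Lemma 5.2** (The correction is negligible). *We have $\|U-W\|+\|\nabla(U-W)\|=o(1)$ and*
$$(5.3)\qquad \|\partial_tU+U\cdot\nabla U\|=o(1),\qquad \Delta U=g\,\partial_\rho U+\tilde b+\operatorname{div}\tilde F,\qquad \|\tilde b\|+\|\tilde F\|=o(1).$$

*Proof.* Put $R=W-U$. The Poincaré inequality on the circle and Lemma 4.2 give
$$\|R\|^2\le\frac1n\sum_i\int(\partial_iW_i)^2dx=o(1).$$
Since $\Pi$ is an orthogonal projection which commutes with derivatives,
$$\|\nabla R\|^2=\langle\nabla W,\nabla R\rangle=-\langle g\,\partial_\rho W+b,R\rangle+\langle F,\nabla R\rangle=o(1).$$
The formula for $\Delta U$ follows by applying $\Pi$ to that for $\Delta W$. Here $\tilde b=\Pi b$, and $\tilde F$ is obtained by averaging the $i$-th row of $F$ over $x_i$.

For the transport term, write
$$\partial_tU+U\cdot\nabla U=\Pi(\partial_tW+W\cdot\nabla W)-R\cdot\nabla U+J,$$
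where
$$J_i(x)=\frac1{2\pi}\int_{-\pi}^\pi\big(W(x)-W(x+se_i)\big)\cdot\nabla W_i(x+se_i)\,ds .$$
The first two terms are $o(1)$ in norm by Lemmas 4.2 and 5.1.

In $J_i$, write the difference as $-\int_0^s\partial_iW(x+s'e_i)\,ds'$. Since $\nabla U_i$ does not depend on $x_i$,
$$\nabla W_i(x+se_i)=\nabla W_i(x+s'e_i)+\nabla R_i(x+se_i)-\nabla R_i(x+s'e_i).$$
Now $\partial_iW\cdot\nabla W_i=((\nabla W)^2)_{ii}$, and $|\partial_iW|\le C$ by (4.5). Hence
$$|J_i(x)|\le C\int_{-\pi}^\pi\Big(\big|((\nabla W)^2)_{ii}\big|+|\nabla R_i|\Big)(x+se_i)\,ds .$$
Squaring, integrating and summing over $i$, we obtain $\|J\|=o(1)$ from Lemma 4.2. □

## 6. NAVIER–STOKES DYNAMICS

By (5.3), the Euler flow moves $U(t,\rho)$ in the variable $t$, and the heat flow moves it in the variable $\rho$ at speed $g$. The Navier–Stokes flow should therefore follow the curve (1.2). We now prove this.

The convergence below is in probability and is uniform over the choice of solution: each error is bounded by a quantity which depends only on the initial data and tends to zero in probability.

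**Theorem 6.1** (The limit of large dimension). *Let $\nu_n\ge0$ converge to $\nu\ge0$. Let $T<\infty$, and assume $T<t_*$ if $\nu=0$. Let $u$ be any solution of (2.1) on $[0,T]\times\mathbb T^n$ with viscosity $\nu_n$ and data (2.2). Let $\rho(t)$ solve (1.2). Then, as $n\to\infty$:*

*(i) For each $t\le T$ there is a random set $\mathcal G_t\subset\mathbb T^n$, with $|\mathcal G_t|\to1$, on which (1.3) has exactly one solution $v$. On this set put*
$$M=M_0(I+tM_0)^{-1},\qquad M_0=\nabla f^{\rho(t)}(x-tv),$$
*and extend $v$ and $M$ by zero. Then $\|u(t)-v(t)\|\to0$.*

*(ii) Uniformly for $t\le T$,*
$$\|u(t)\|^2\to\Phi(\rho(t)),\qquad 2\nu_n\int_0^t\|\nabla u\|^2ds\to\Phi(0)-\Phi(\rho(t)).$$

*(iii) If $\nu>0$, then*
$$\int_0^T\|\nabla u-M\|^2dt\to0,\qquad \int_0^T\!\!\int_{\mathbb T^n}\bigg|\frac{|\nabla u|^2}n-\frac{\Omega(\rho(t))}{1-t^2\Omega(\rho(t))}\bigg|\,dx\,dt\to0 .$$

*Proof.* By Lemma 2.2, we can choose $D$ to contain the curve $(t,\rho(t))$, $0\le t\le T$. Put $\bar U(t)=U(t,\rho(t),\cdot)$ and $w=u-\bar U$. Since $\rho'=\nu g$, Lemma 5.2 gives
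$$\partial_t\bar U+\bar U\cdot\nabla\bar U-\nu_n\Delta\bar U=b_n+\operatorname{div}F_n,$$
where
$$\|b_n\|=o(1),\qquad F_n=-\nu\tilde F+(\nu-\nu_n)\nabla\bar U .$$
If $\nu_n>0$, then $\|F_n\|^2/\nu_n=o(1)$, both when $\nu>0$ and when $\nu=0$. For large $n$, the case $\nu_n=0$ occurs only if $\nu=0$. Then $F_n=0$, and the terms containing $F_n$ or $\nabla w$ below are absent.

The field $\bar U$ is smooth and divergence free. Testing the weak formulation with it and using the energy inequality gives the relative energy inequality, as in [13, §4.4]:
$$\frac12\|w(t)\|^2+\nu_n\int_0^t\|\nabla w\|^2\le\frac12\|w(0)\|^2-\int_0^t\Big(\langle w\cdot\nabla\bar U,w\rangle+\langle b_n,w\rangle-\langle F_n,\nabla w\rangle\Big).$$
Lemma 5.1 gives $|\langle w\cdot\nabla\bar U,w\rangle|\le C\|w\|^2$, with $C$ independent of $n$. By Young's and Gronwall's inequalities,
$$(6.1)\qquad \sup_{t\le T}\|w\|^2+\nu_n\int_0^T\|\nabla w\|^2\le C\Big(\|w(0)\|^2+\int_0^T\Big(\|b_n\|^2+\frac{\|F_n\|^2}{\nu_n}\Big)\Big).$$
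At $z=(0,0)$ we have $W=f$ on $\mathcal G_z$. Thus $\|w(0)\|\to0$, by (2.4), (4.1) and Lemma 5.2. The right side of (6.1) therefore tends to zero.

Take $\mathcal G_t=\mathcal G_{(t,\rho(t))}$. On this set $v=V=W$ and $M=\nabla W$. Assertions (i) and (iii) now follow from (6.1), (4.1), (4.5) and Lemmas 4.2 and 5.2.

The same facts give (ii) at each fixed $t$, because
$$2\nu g\Omega=2\Omega\rho'=-\frac d{dt}\Phi(\rho(t)).$$
The convergence is uniform since $\|\bar U(t)\|^2$ is uniformly Lipschitz in $t$, and the dissipated energy is monotone in $t$. □

We turn to the energy spectrum,
$$E_j^{(n)}(t)=\frac1n\sum_{|k|^2=j}|\hat u(t,k)|^2 .$$
Let $\varphi(\zeta)=\sum_jm_j\zeta^j$, and let $[\zeta^a]$ denote the coefficient of $\zeta^a$.

**Theorem 6.2** (Energy spectrum). *In the setting of Theorem 6.1, for each $t\le T$ the sequence $(E_j^{(n)}(t))_{j\ge1}$ converges in $\ell^1$, in probability, to*
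$$(6.2)\qquad E_j(t)=\frac1j\,e^{-j(2\rho+t^2\Phi(\rho))}\,[\zeta^{j-1}]\Big(\varphi'(\zeta)\,e^{jt^2\varphi(\zeta)}\Big),\qquad \rho=\rho(t).$$
*Equivalently, for $r\ge0$,*
$$(6.3)\qquad \sum_jE_je^{-2jr}=\Phi(s),\quad\text{where } s\ge\rho\ \text{ solves }\ r=s-\rho+\frac{t^2}2\big(\Phi(s)-\Phi(\rho)\big).$$

*Proof.* Fix $t$ and $r_0>0$. Let $s(r)$ solve $s'=g(t,s)$ with $s(0)=\rho(t)$. Since $\Omega$ decreases, $(t,s(r))$ stays in the subcritical region. Integrating $(1-t^2\Omega(s))s'=1$ gives the relation between $r$ and $s$ in (6.3). Choose $D$ to contain this curve for $r\le r_0$, as well as the curve used in Theorem 6.1.

By (5.3), the field $Z(r)=U(t,s(r),\cdot)$ satisfies
$$\partial_rZ-\Delta Z=-\tilde b-\operatorname{div}\tilde F .$$
The energy estimate for the heat equation gives $\|Z(r)-e^{r\Delta}Z(0)\|\to0$. Also $\|u(t)-Z(0)\|\to0$ and $\|Z(r)\|^2\to\Phi(s(r))$. Hence
$$\sum_jE_j^{(n)}e^{-2jr}=\|e^{r\Delta}u(t)\|^2\to\Phi(s(r))\qquad\text{for every }r\ge0 .$$
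The continuity theorem for generating functions gives convergence of each coefficient. Convergence of the total mass, which is the case $r=0$, upgrades this to convergence in $\ell^1$.

With $\zeta=e^{-2s}$, the relation in (6.3) reads
$$\zeta=e^{-2r}\,e^{-2\rho-t^2\Phi(\rho)}\,e^{t^2\varphi(\zeta)},$$
and $\zeta\to0$ as $r\to\infty$. Since $\Phi(s)=\varphi(\zeta)$, Lagrange's inversion formula yields (6.2). □

*Remark* 6.3 (Restricted Euler dynamics). At fixed $\rho$, the matrix $M$ solves $(\partial_t+V\cdot\nabla)M+M^2=0$, and $\frac1n\operatorname{tr}M^2$ is typically small by Lemma 3.1. Thus $M$ solves the restricted Euler equation
$$\frac d{dt}M+M^2=\frac1n(\operatorname{tr}M^2)\,I$$
up to a vanishing error. Its eigenvalues are $\lambda_0/(1+t\lambda_0)$, where $\lambda_0$ runs over the eigenvalues of $M_0$.

By the circular law [2] and Lemma 3.3, at most points $x$ the $\lambda_0$ are asymptotically uniformly distributed in the disc of radius $\sqrt{\Omega(\rho)}$. For $\nu=0$, the leftmost point of the limiting spectrum of $M$ is therefore $-1/(t_*-t)$. This identifies $t_*$ as the restricted Euler breakdown time.

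## 7. THE VANISHING VISCOSITY LIMIT

Let $E_j^*(t)$ be given by (6.2) with $\rho=\rho_*(t)$. Put
$$E^*(t)=\Phi(\rho_*(t)),\qquad P(t)=\sum_jj^2m_je^{-2j\rho_*(t)}.$$

**Theorem 7.1** (Breakdown, dissipation and cascade). *In the limit $n\to\infty$ followed by $\nu\to0$, the energy $\|u(t)\|^2$ converges to $E^*(t)$, and the spectrum converges in $\ell^1$ to $(E_j^*(t))$. These limits have the following properties.*

*(i) For $t<t_*$ the energy is conserved, and the enstrophy is*
$$\sum_jjE_j^*(t)=\frac1{t_*^2-t^2}.$$

*(ii) For all $t$,*
$$\lim_{\nu\to0}\lim_{n\to\infty}\ \nu\int_0^t\|\nabla u\|^2ds=\int_0^t\varepsilon(s)\,ds,\qquad \varepsilon(t)=\begin{cases}0,&t<t_*,\\ \dfrac1{t^5P(t)}>0,&t\ge t_*.\end{cases}$$
*As $t\to\infty$, $E^*(t)\sim1/(j_0t^2)$, where $j_0$ is the first shell with $m_{j_0}>0$.*

*(iii) For $t\ge t_*$ the spectrum has a $k^{-2}$ tail, in the sense that*
$$\sum_{j>\kappa^2}E_j^*(t)\sim\sqrt{\frac{2\varepsilon(t)}{\pi t}}\ \frac1\kappa\qquad\text{as }\kappa\to\infty .$$

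*(iv) In the variable $\tau=t^2\ne t_*^2$, the numbers $c_j=E_j^*/j$ solve Smoluchowski's equation with multiplicative kernel,*
$$\frac{dc_j}{d\tau}=\frac12\sum_{i+l=j}il\,c_ic_l-jc_j\sum_{l\ge1}lc_l .$$

*Proof.* The energy and each $E_j$ converge by Theorems 6.1 and 6.2 and Lemma 2.2.

For $s>\rho_*$, the function $r(s)$ in (6.3) has derivative $1-t^2\Omega(s)>0$. We may therefore pass to the limit in (6.3) and obtain the same formula for
$$\mathcal C(t,r)=\sum_jE_j^*e^{-2jr},\qquad r>0,$$
with $\rho=\rho_*$. Letting $r\downarrow0$ gives $\sum_jE_j^*=E^*$, and hence the convergence in $\ell^1$.

(i) For $t<t_*$ we have $\rho_*=0$, and
$$\sum_jjE_j^*=-\frac12\partial_r\mathcal C\Big|_{r=0+}=\frac{\Omega(0)}{1-t^2\Omega(0)}=\frac1{t_*^2-t^2}.$$

(ii) By Theorem 6.1(ii), the limiting dissipation is $\frac12(\Phi(0)-E^*(t))$. For $t>t_*$, differentiating $\Omega(\rho_*)=t^{-2}$ gives $\rho_*'=1/(t^3P)$. Hence
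$$-\frac12\frac{dE^*}{dt}=\Omega(\rho_*)\,\rho_*'=\frac1{t^5P}.$$
The decay law follows because $\Phi(\rho)/\Omega(\rho)\to1/j_0$ as $\rho\to\infty$.

(iii) For $t\ge t_*$, the linear term in the expansion of $r(s)$ at $\rho_*$ vanishes. Since $\Phi''(\rho_*)=4P$, we get $r\sim t^2P\,(s-\rho_*)^2$. Consequently, as $r\downarrow0$,
$$\sum_j(1-e^{-2jr})E_j^*\sim\frac2{t^2}(s-\rho_*)\sim\sqrt{\frac{2\varepsilon}t}\,\sqrt{2r}.$$
By Karamata's Tauberian theorem [9, §XIII.5], if $a_j\ge0$ and $\sum_j(1-e^{-\lambda j})a_j\sim L\sqrt\lambda$ as $\lambda\downarrow0$, then $\sum_{j>J}a_j\sim L/\sqrt{\pi J}$. Take $\lambda=2r$ and $J=\kappa^2$.

(iv) On both sides of $t_*$ we have $(1-\tau\Omega(\rho_*))\,d\rho_*/d\tau=0$. Differentiating (6.3) therefore gives
$$\partial_\tau\mathcal C=\frac12(E^*-\mathcal C)\,\partial_r\mathcal C .$$
Comparing coefficients of $e^{-2jr}$,
$$\frac{dE_j^*}{d\tau}=\sum_{i+l=j}iE_i^*E_l^*-jE_j^*E^* .$$
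Symmetrizing the sum and dividing by $j$ gives the assertion. □

*Remark* 7.2. The coagulating "size" is $|k|^2$, which is additive over the right-angled triads of [10], and the "mass" is the energy. The mass lost at gelation is the anomalously dissipated energy. The solution in (iv) is the classical one of Stockmayer type, in which the gel no longer interacts with finite clusters; see [17]. Viscosity selects this solution.

*Remark* 7.3. For $t<t_*$ the order of the limits is immaterial for the energy and its spectrum, since Theorems 6.1 and 6.2 allow any sequence $\nu_n\to0$. They also cover Euler solutions with the energy inequality. For such solutions, Fatou's lemma shows that the enstrophy is asymptotically at least $1/(t_*^2-t^2)$. Beyond $t_*$, a diagonal argument gives the energy and dissipation laws of Theorem 7.1 along some sequence $\nu_n\to0$.

## 8. CONCLUDING REMARKS

For the ensemble (2.2), the restricted models of [14] describe the Navier–Stokes flow exactly in the limit $n\to\infty$. The pressure drops out, the gradient is given by Riccati dynamics, and viscosity holds that dynamics below its critical threshold.

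*Remark* 8.1. *Scaling without shocks.* The exponent in Theorem 7.1(iii) is the second-order Burgers exponent proposed in [8], rather than Kolmogorov's. Yet by Theorem 6.1(iii) the dissipation is spatially uniform in the limit, so it is not carried by shocks. The $k^{-2}$ tail comes from the edge of the spectrum of $M_0$ reaching $-1/t$ at most points of the box at once. The predictions in [8, 16] concern forced, isotropic turbulence. Our theorems concern decaying flow in a periodic box, with $n\to\infty$ taken first.

*Remark* 8.2. *What the limit does not see.* All estimates are averages over space and over velocity components. They allow singularities on sets of vanishing measure, and they do not decide regularity for any fixed $n$. Also, Theorem 6.1(iii) compares $\nabla u$ with $M$ in the Frobenius norm. This controls the distributions of the singular values and of the strain eigenvalues of $\nabla u$. It does not control the complex eigenvalues of this non-normal matrix, and Remark 6.3 is a statement about $M$.

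## 9. APPENDIX. UNIFORM BOUNDS FOR THE GAUSSIAN FIELD

*Proof of Lemma 2.1.* It suffices to treat a single shell,
$$h=(\#S_j)^{-1/2}\sum_{k\in S_j}\gamma_ke^{ik\cdot y},$$
because $f^\rho$ and $\Delta f^\rho$ are combinations of these with bounded coefficients. For unit vectors $\zeta,\xi,\eta$ and $a\in\{1,2\}$, consider the scalar fields
$$(9.1)\qquad \zeta\cdot h,\qquad \zeta\cdot\sum_l\xi_l\,\partial_l^ah,\qquad \zeta\cdot\sum_{l\ne q}\xi_l\eta_q\,\partial_l^a\partial_qh .$$
At each point these are centered Gaussians. Their variances are the averages over $S_j$ of the squared moduli of the symbols.

Each $k\in S_j$ has $j$ nonzero entries. A given entry is nonzero for a fraction $j/n$ of these $k$, and two given entries for a fraction at most $j^2/n^2$. By the Cauchy–Schwarz inequality, the three variances are at most $1$, $j^2/n$ and $j^4/n^2$, respectively.

Let $\psi$ be any of the fields (9.1). The frequencies of $s\mapsto\psi(y+s\theta)$ are bounded by $K\max_l|\theta_l|$. Bernstein's inequality therefore gives
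$$(9.2)\qquad |\psi(y+\theta)-\psi(y)|\le K\max_l|\theta_l|\,\sup|\psi| .$$
Thus $\sup|\psi|$ is at most twice its maximum on a grid of mesh at most $1/(2K)$. By multilinearity, at the cost of a further factor $4$, we may restrict $\zeta,\xi,\eta$ to $\frac14$-nets of the unit sphere.

Only $e^{Cn}$ Gaussian variables remain. With probability at least $1-e^{-n}$, each of them is at most $C'\sqrt n$ times its standard deviation. On this event the three fields in (9.1) are bounded by $C\sqrt n$, $C$ and $Cn^{-1/2}$, uniformly in $y,\zeta,\xi,\eta$. This proves (2.5), and (9.2) then gives (2.6).

For (2.7), note that $\partial_l^3h=-\partial_lh$, since $k_l\in\{0,\pm1\}$. Set
$$Z(s)=(\nabla h+iN)(y+s\theta),\qquad \Theta=\mathrm{diag}(\theta_l).$$
The bound on the third field in (9.1), for $a=1$ and $a=2$, gives
$$|Z'+iZ\Theta|_{op}\le Cn^{-1/2}|\theta| .$$
Since $e^{is\Theta}$ is unitary, $|Z(1)-Z(0)e^{-i\Theta}|_{op}\le Cn^{-1/2}|\theta|$. Taking real parts yields (2.7). □
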